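# On adaptive confidence bands for log-concave densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Confidence bands for an unknown log-concave density on $\mathbb R^d$, $d\ge1$, are studied, the size of a band being its volume. It is shown that a single honest band has, at every log-concave density, the smallest expected volume that any honest band can have at that density, up to a factor depending only on $d$ and the level. No logarithmic factor is lost and no density is removed from the model. The optimal volume is expressed through the local geometry of the density. The lower bound rests on the reduction from bands to tests of Hoffmann and Nickl [*Ann. Statist.* **39** (2011) 2383–2409], carried out separately at each density. As consequences, the minimax volume has exact order $(\log n/n)^{2/(d+4)}$, and the order $n^{-1/2}$ is attained at piecewise log-affine densities in every dimension.

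## 1. Introduction

An adaptive estimator is accurate whenever the unknown function happens to be simple. An adaptive confidence set has to do more: it must also rule out the complicated functions that could have produced the same data. In smoothness classes this is generally impossible, as Low [21] showed. Hoffmann and Nickl [16], following Giné and Nickl [14], identified the obstruction with a testing problem. A narrow honest band yields a test against many local perturbations, and adaptation between two Hölder balls becomes possible precisely when the alternatives that no test can detect are removed.

We use this principle for a different problem, in which there is no smoothness scale and nothing is removed. The model is the class of log-concave densities on $\mathbb R^d$. Estimation in this class is well understood; see [5, 12, 18, 19] and the survey [23]. Much less is known about inference. We determine, at each density, which perturbations are undetectable, and we show that they are the only obstacle to a small confidence band.

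Let $\mathcal F$ be the set of upper semicontinuous log-concave probability densities on $\mathbb R^d$, and let $X_1,\dots,X_n$ be i.i.d. with density $f\in\mathcal F$ and joint law $\Pr_f$. A band $C_n$ is a family of intervals $[L(x),U(x)]$, $x\in\mathbb R^d$, depending measurably on $x$ and the sample. It is *honest* with level $\alpha$ if
$$
\inf_{f\in\mathcal F}{\Pr}_f\big(L(x)\le f(x)\le U(x)\ \ \forall x\in\mathbb R^d\big)\ge1-\alpha. \tag{1.1}
$$
Log-concave densities may jump at the boundary of an unknown support, so the maximal width is not a useful measure of size. We use the volume $|C_n|=\int(U-L)$, which is invariant under affine changes of coordinates. The best possible performance at $f$ is
$$
V_n(f)=\inf\{E_f|C_n| : C_n\text{ satisfies (1.1)}\}. \tag{1.2}
$$
The bands in (1.2) may be designed for this particular $f$. The question is whether one band can be as good as all of them, and how large $V_n(f)$ is.

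This type of benchmark is due to Cai, Low and Xia [4], who attained it for the value of a univariate regression function at one point.

**Theorem 1 (Cai, Low and Xia).** *Consider the Gaussian white noise model on $[-1/2,1/2]$ with a convex drift $f$, and a fixed small $\alpha$. There is an honest confidence interval for $f(0)$ whose expected length, at every convex $f$, is within a constant factor of the smallest expected length of an honest interval at that $f$.*

For bands, the results we know of are of a different kind. Hengartner and Stark [15] constructed finite-sample envelopes for monotone and unimodal densities on the line. Dümbgen [9] obtained bands for monotone and convex regression functions that adapt to Hölder smoothness, and Datta, Mukherjee and Sen [6] extended them to several variables. The closest work is that of Walther, Ali, Shen and Boyd [24]. They construct honest bands for univariate log-concave densities, with nearly parametric width when $\log f$ is piecewise affine. Asymptotic pointwise intervals for $d=1$ are given in [7]. To our knowledge, no honest band with a rate guarantee was available for log-concave densities in dimension $d\ge2$, and neither the order of (1.2) nor its attainability was known in any dimension.

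The answer involves the following quantities. Write $\phi=-\log f$, and let $\Omega_f$ be the set of interior points of $\{f>0\}$ at which $\phi$ is differentiable. This set has probability one under $f$. For $x\in\Omega_f$ and $0<t\le1$ put
$$
\psi_x(h)=\phi(x+h)-\phi(x)-\langle\nabla\phi(x),h\rangle\ge0,
$$
$$
B(x,t)=\{h:\ \psi_x(h)\le t,\ \psi_x(-h)\le t,\ |\langle\nabla\phi(x),h\rangle|\le1\},\qquad m(x,t)=f(x)|B(x,t)|,
$$
where $|\cdot|$ denotes Lebesgue measure. Up to constants, $m(x,t)$ is the probability of a symmetric neighbourhood of $x$ on which $\log f$ is affine to within $t$. The sets $B(x,t)$ are a version for functions of Macbeath's regions [22]. With $\Lambda(p)=\log(e+1/p)$, define
$$
t_n(x)=\sup\{t\in(0,1]:\ nt^2m(x,t)\le\Lambda(m(x,t))\},\qquad r_n(f)=\int_{\Omega_f}t_n(x)f(x)\,dx. \tag{1.3}
$$

These definitions come from testing. One can lower $\log f(x)$ by $t$ without leaving $\mathcal F$ by cutting a cap off the graph of $\log f$, at a Kullback–Leibler cost of order $nt^2m(x,t)$ at most. If the position of the cap is unknown, a test also pays for the search, and this is the role of $\Lambda$.

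**Theorem 2.** *Let $d\ge1$ and $0<\alpha<1/2$. There is an honest, affine equivariant band $\hat C_n=[\hat L,\hat U]$ such that*
$$
E_f|\hat C_n|\le C\,V_n(f)\qquad\text{for every }f\in\mathcal F\text{ and every }n\ge n_0 .
$$
*More precisely, the following hold for all $f\in\mathcal F$ and $n\ge n_0$. The positive constants $c,C,n_0$ depend only on $d$ and $\alpha$.*

*(a) Every honest band satisfies $E_f|C_n|\ge c\,r_n(f)$.*

*(b) The band $\hat C_n$ satisfies $E_f|\hat C_n|\le C\,r_n(f)$.*

*(c) Both bounds are local. Every honest band satisfies*
$$
E_f\int_A(U-L)\ge c\int_At_nf-Cn^{-1/2}
$$
*for all Borel sets $A\subset\Omega_f$. With probability at least $1-\alpha$, the inequality $\hat U(x)-\hat L(x)\le Ct_n(x)f(x)$ holds simultaneously for all $x\in\Omega_f$ with $t_n(x)\le c$.*

Since the statement concerns each $f$ separately, it decides every adaptation problem for the volume of bands that are honest over $\mathcal F$.

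**Corollary 1.** *Let $(\mathcal F_i)_{i\in I}$ be arbitrary subclasses of $\mathcal F$, and let $\rho_{n,i}>0$. An honest band with $\sup_{f\in\mathcal F_i}E_f|C_n|=O(\rho_{n,i})$, uniformly in $i$, exists if and only if $\sup_{f\in\mathcal F_i}r_n(f)=O(\rho_{n,i})$, uniformly in $i$. In that case $\hat C_n$ is such a band.*

Three questions remain.

(i) How large can $r_n(f)$ be, and how does it behave for a fixed $f$?

(ii) At which densities is it much smaller than in the worst case?

(iii) Can $\hat C_n$ be used in practice?

Concerning (i), Theorem 3 shows that the minimax volume has order $(\log n/n)^{2/(d+4)}$. At this scale $r_n(f)$ converges, for every $f$, to an affine invariant curvature integral. The worst case rate therefore already occurs at the Gaussian density, and Low's obstruction persists for smoothness beyond order two.

Concerning (ii), Proposition 2 gives the bound $\sqrt{k\log(e+k)/n}$ for densities with $k$ log-affine pieces, in every dimension. It also gives lower-dimensional rates for certain densities that are flat in unknown directions.

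We do not settle (iii). The band has no bandwidth and needs no information on the location, scale or support of $f$. However, our constants grow quickly with $d$, and we give no efficient algorithm.

We close with the origin of the arguments. The lower bound follows the proof of Theorem 2 in [16], which uses Ingster's second moment method [17]. Two additions are needed. Wavelet perturbations must be replaced by caps, which overlap and whose shapes depend on $f$. Also, one hidden perturbation only forces a band to be wide somewhere, whereas we need it to be wide at a fixed proportion of points. We therefore hide many caps and use their exchangeability. A lower bound for the average width of bands over Hölder classes appears in [3].

The upper bound inverts a multiscale test under the shape constraint, as in [9, 15, 24], with a scale-dependent calibration in the spirit of [10]. Comparison of log-concave laws over a Vapnik–Chervonenkis class was used for estimation in [8]. The relation between caps and Macbeath regions of convex bodies goes back to [11] and [1].

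## 2. Proof of Theorem 2 and further results

Throughout, $n\ge3$, $\varepsilon_n=(\log n)/n$, $P_f(A)=\int_Af$, and $P_n$ is the empirical measure. Constants $c,C>0$ depend only on $d$ and $\alpha$ and may change from line to line. If $K$ is a closed convex set with the origin in its interior, $\|h\|_K=\inf\{s>0:h\in sK\}$ is its gauge. For bounded $K$ and $\gamma>0$ one has $\int e^{-\gamma\|h\|_K}dh=d!\,\gamma^{-d}|K|$. A *parallelotope* is the image of $[-1,1]^d$ under an invertible affine map.

We use four elementary facts.

* **(F1)** If $A\subset\mathbb R^d$ is compact and convex, with centroid $\zeta$ in its affine hull, then $\zeta-A\subset d(A-\zeta)$ (Minkowski). Hence $A-A\subset(d+1)(A-\zeta)$.
* **(F2)** A centrally symmetric convex body $B$ contains a concentric parallelotope of volume at least $d^{-d}|B|$ (John's theorem). By (F1), any convex body $K$ contains a parallelotope of volume at least $d^{-2d}|K|$ centred at its centroid.
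* **(F3)** If one point is chosen in each of the $2^d$ corner cubes $\prod_i(\pm[1/3,1])$, their convex hull contains $[-1/3,1/3]^d$. This follows by comparing support functions.
* **(F4)** Let $M=\max f$. The sets $K_b=\{f\ge b\}$, $0<b<M$, are convex bodies. Dilation about a mode gives $|K_{Me^{-s'}}|\le(s'/s)^d|K_{Me^{-s}}|$ for $s'\ge s>0$.

The function $\Lambda\ge1$ is decreasing, $p\Lambda(p)$ is increasing, and
$$
\Lambda(sp)\le(1+\log(1/s))\Lambda(p)\le2s^{-1/2}\Lambda(p),\qquad0<s\le1. \tag{2.1}
$$

Since $f\ge e^{-2}f(x)$ on $x+B(x,t)$, the set $B(x,t)$ is a symmetric convex body and $m(x,t)\le e^2$. By convexity, $s^dm(x,t)\le m(x,st)\le m(x,t)$ for $0<s\le1$. Thus $m(x,\cdot)$ is continuous and nondecreasing, and the inequality in (1.3) is an equality at $t=t_n(x)$ whenever $t_n(x)<1$. Moreover $(e\sqrt n)^{-1}\le r_n(f)\le1$.

For $0<t\le1$ let $p_n(t)$ solve $nt^2p=\Lambda(p)$. Then
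$$
t_n(x)\ge t\iff m(x,t)\le p_n(t),\qquad\text{and}\qquad\frac1n\le p_n(t)\le\frac{2\varepsilon_n}{t^2}. \tag{2.2}
$$

Finally, if $g$ is a density, $v\ge0$ and $g'=ge^{-v}/\int ge^{-v}$, then
$$
\mathrm{KL}(g,g')=\int gv+\log\int ge^{-v}\le\int g\,(v+e^{-v}-1)\le\frac12\int gv^2. \tag{2.3}
$$

### 2.1. Proof of Theorem 2

We give the statistical arguments here. Two deterministic statements, Lemma 1 and Proposition 1, are proved in Section 3.

**Lower bound.** The perturbations are provided by the following lemma. Put $\beta=1/(32d)$.

**Lemma 1.** *Let $f\in\mathcal F$ and $0<t\le1$. There are affine functions $\ell_x$, depending measurably on $x\in\Omega_f$, such that $u_x=(\ell_x-\phi)_+$ satisfies $u_x(x)=t$ and has the following properties.*

*(a) $\int fu_x^i\le Ct^im(x,t)$ for $i=1,2$.*

*(b) Suppose that $A\subset\{x\in\Omega_f:m(x,t)\le p\}$ and $P_f(A)\ge p^{3/4}$. With $\nu=P_f(\cdot\mid A)$ and $\Gamma(x,x')=\int fu_xu_{x'}$,*
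$$
\iint\Gamma\,d\nu\,d\nu\le Ct^2p^{1+\beta}.
$$

Let $[L,U]$ be an honest band.

*Step 1.* We claim that there is $p_0=p_0(d,\alpha)>0$ with the following property. If $p=p_n(t)\le p_0$, $A\subset\{x\in\Omega_f:m(x,t)\le p\}$ and $P_f(A)\ge p^{3/4}$, then
$$
E_f\int_A(U-L)\ge c\,t\,P_f(A). \tag{2.4}
$$
We shall choose first $\delta\in(0,1)$ and then $p_0$ small. Until $\delta$ is fixed, constants do not depend on it.

Apply Lemma 1 with $\delta t$ in place of $t$, noting that $m(x,\delta t)\le p$ on $A$. Let $k=\lfloor p^{-\beta/4}\rfloor$, draw $\xi_1,\dots,\xi_{k+1}$ independently from $\nu$, and define densities
$$
g_0=f,\qquad g_j=Z_j^{-1}f\exp\Big(-\max_{i\le j}u_{\xi_i}\Big),\quad1\le j\le k+1,
$$
with normalising constants $Z_j$ and $Z_0=1$. Up to an additive constant, $-\log g_j$ equals $\max(\phi,\ell_{\xi_1},\dots,\ell_{\xi_j})$, so $g_j\in\mathcal F$. By Lemma 1(a), for small $p_0$,
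$$
1\ge Z_j\ge1-C(k+1)\delta tp\ge1-\delta t/4 .
$$
Consequently $g_j\le4f/3$ and
$$
g_j(\xi_i)\le e^{-\delta t/2}f(\xi_i),\qquad i\le j. \tag{2.5}
$$
Let $\mathbb P_j$ be the joint law of $\xi_1,\dots,\xi_{k+1}$ and a sample of size $n$ from $g_j$. Let $\mathbb Q_j$ be the marginal law of the sample, so that $\mathbb Q_0=\Pr_f$.

We first show that no test distinguishes $\mathbb Q_0$ from $\mathbb Q_k$. Fix $\xi_1,\dots,\xi_j$. If $\xi_{j+1}=x$, then
$$
\frac{g_{j+1}}{g_j}=\frac{e^{-v_x}}{\int g_je^{-v_x}},\qquad\text{where }0\le v_x\le u_x\text{ and }\int g_je^{-v_x}=\frac{Z_{j+1}}{Z_j}\ge\frac34 .
$$
The covariance of $e^{-v_x}$ and $e^{-v_{x'}}$ under $g_j$ is at most $\int g_j(1-e^{-v_x})(1-e^{-v_{x'}})\le\frac43\Gamma(x,x')$. Hence the inner product in $L^2(g_j)$ of the likelihood ratios for $x$ and $x'$ is at most $1+3\Gamma(x,x')$.

By Lemma 1(a) and the Cauchy–Schwarz inequality, $n\Gamma\le C\delta^2nt^2p=C\delta^2\Lambda(p)$. So the $\chi^2$-divergence of $\int g_{j+1}^{\otimes n}d\nu(\xi_{j+1})$ from $g_j^{\otimes n}$ is at most
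$$
\iint(e^{3n\Gamma}-1)\,d\nu\,d\nu\le e^{C\delta^2\Lambda(p)}\iint3n\Gamma\,d\nu\,d\nu\le Ce^{C\delta^2\Lambda(p)}\Lambda(p)p^\beta\le p^{3\beta/4},
$$
by Lemma 1(b), for small $\delta$ and $p_0$. Averaging over $\xi_1,\dots,\xi_j$ and summing over $j<k$ gives
$$
\mathrm{TV}(\mathbb Q_0,\mathbb Q_k)\le kp^{3\beta/8}\le p^{\beta/8}. \tag{2.6}
$$
By (2.3) we also have
$$
\mathrm{KL}(\mathbb P_k,\mathbb P_{k+1})\le C\delta^2\Lambda(p). \tag{2.7}
$$

Now consider the set of points at which the band excludes a cap,
$$
N=\{x\in A:L(x)>e^{-\delta t/2}f(x)\},
$$
which depends only on the sample, and the event
$$
G=\{\xi_{k+1}\in N,\ \xi_1,\dots,\xi_k\notin N\}.
$$
The law $\mathbb P_{k+1}$ is invariant under permutations of the $\xi_i$. The $k+1$ events that $\xi_i$ alone belongs to $N$ are disjoint, so $\mathbb P_{k+1}(G)\le1/(k+1)$.

Under $\mathbb P_k$, the point $\xi_{k+1}$ is independent of the sample. Also, honesty at $g_k$ and (2.5) show that $\xi_1,\dots,\xi_k\notin N$ with probability at least $1-\alpha$. Therefore
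$$
\mathbb P_k(G)\ge E_{\mathbb Q_k}\nu(N)-\alpha .
$$

Any two laws satisfy $\mathbb P(G)\log(1/\mathbb P'(G))\le\mathrm{KL}(\mathbb P,\mathbb P')+\log2$. Combining this with (2.6), (2.7) and $\log(k+1)\ge(\beta/4)\log(1/p)$, we obtain
$$
E_f\nu(N)\le\alpha+C\delta^2+\frac C{\log(1/p)}+p^{\beta/8}\le\frac12,
$$
where $\delta$ and $p_0$ are now fixed small enough. If $x\in A\setminus N$ and $U(x)\ge f(x)$, then $U(x)-L(x)\ge(1-e^{-\delta t/2})f(x)$. Honesty at $f$ thus gives
$$
E_f\int_A(U-L)\ge(1-e^{-\delta t/2})\,P_f(A)\,(1/2-\alpha),
$$
which proves (2.4).

*Step 2.* We show that $E_f|C_n|\ge cn^{-1/2}$. Let $\tau$ be an affine function with mean zero and variance one under $P_f$. Its law is log-concave. By [20], its density is at most one and it gives mass at least $1/e$ to each side of zero. In particular $P_f(\tau\ge1/10)\ge1/4$.

Put $s=(1-2\alpha)/\sqrt n$ and $g=fe^{-s\tau_+}/Z\in\mathcal F$. Then
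$$
\int|f-g|\ge P_f(\tau\le0)(1-Z)\ge cs .
$$
By (2.3) and Pinsker's inequality, $\mathrm{TV}(\Pr_f,\Pr_g)\le(1-2\alpha)/2$. So for every $x$, the interval $[L(x),U(x)]$ contains both $f(x)$ and $g(x)$ with $\Pr_f$-probability at least $(1-2\alpha)/2$. Integration over $x$ proves the claim.

*Step 3.* Let $A\subset\Omega_f$ be any Borel set. For $j\ge0$ put
$$
A_j=\{x\in A:2^{-j}\le t_n(x)<2^{1-j}\},\qquad p_j=p_n(2^{-j}).
$$
Then $\int_At_nf\le2\sum_j2^{-j}P_f(A_j)$, and $m(x,2^{-j})\le p_j$ on $A_j$ by (2.2). The ratio $p_j/\Lambda(p_j)=4^j/n$ grows by a factor four at each step, so (2.1) gives $p_{j+1}\ge2p_j$. We divide the indices into three groups.

* If $p_j>p_0$, then $2^{-j}=\sqrt{\Lambda(p_j)/(np_j)}\le Cn^{-1/2}$. These indices contribute at most $Cn^{-1/2}$ in total.
* If $p_j\le p_0$ and $P_f(A_j)<p_j^{3/4}$, then $2^{-j}P_f(A_j)\le n^{-1/2}p_j^{1/4}\Lambda(p_j)^{1/2}$. These terms also sum to at most $Cn^{-1/2}$.
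* For all other indices, (2.4) applies to $A_j$.

The sets $A_j$ are disjoint, so
$$
\int_At_nf\le CE_f\int_A(U-L)+Cn^{-1/2}.
$$
This is the first claim of (c). Taking $A=\Omega_f$ and using Step 2 gives (a).

**Upper bound.** Put
$$
\sigma(p)=\sqrt{p\Lambda(p)/n}+\varepsilon_n,\qquad T_n(g)=\sup_Q\frac{|P_n(Q)-P_g(Q)|}{\sigma(P_g(Q))},
$$
where $\sigma(0)=\varepsilon_n$ and $Q$ ranges over all parallelotopes. By Proposition 3 below,
$$
\sup_{f\in\mathcal F}{\Pr}_f(T_n(f)>\lambda)\le Ce^{-c\lambda},\qquad\lambda>0. \tag{2.8}
$$
Choose $\kappa=\kappa(d,\alpha)\ge1$ such that the right side is at most $\alpha$ at $\lambda=\kappa$, and define
$$
\mathcal G_n=\{g\in\mathcal F:T_n(g)\le\kappa\},\qquad\hat L=\inf_{g\in\mathcal G_n}g,\qquad\hat U=\sup_{g\in\mathcal G_n}g .
$$
Set $\hat L=\hat U=0$ if $\mathcal G_n$ is empty. This band is honest and affine equivariant. Its envelopes are universally measurable, because $\mathcal F$ is a Polish space in the $L^1$-metric, evaluation is a Borel map, and rational parallelotopes suffice in $T_n$.

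For $\lambda\ge1$, let $\mathcal G(f,\lambda)$ be the set of $g\in\mathcal F$ such that
$$
|P_g(Q)-P_f(Q)|\le\lambda\,\sigma(P_f(Q))\quad\text{for every parallelotope }Q.
$$

**Proposition 1.** *There is $c_1=c_1(d)>0$ such that the following hold for all $f\in\mathcal F$ and $1\le\lambda\le c_1\varepsilon_n^{-1/2}$.*

*(a) If $x\in\Omega_f$ and $\lambda t_n(x)\le c_1$, then $|g(x)-f(x)|\le C\lambda t_n(x)f(x)$ for all $g\in\mathcal G(f,\lambda)$.*

*(b) $\int\sup_{g\in\mathcal G(f,\lambda)}|g-f|\le C\lambda^2r_n(f)$.*

The function $\sigma$ is increasing, $\sigma(p)/\sqrt p$ is decreasing, and
$$
\sigma(p)\le3\sqrt{p\varepsilon_n}\qquad\text{for }p\ge\varepsilon_n. \tag{2.9}
$$
Let $T=\max(\kappa,T_n(f))$ and $g\in\mathcal G_n$. For a parallelotope $Q$, the numbers $p=P_f(Q)$ and $p'=P_g(Q)$ satisfy $|p-p'|\le T(\sigma(p)+\sigma(p'))$.

If $p'\le4\max(p,\varepsilon_n)$, then $\sigma(p')\le6\sigma(p)$, so $|p-p'|\le7T\sigma(p)$. Otherwise $3p'/4\le6T\sqrt{p'\varepsilon_n}$, so $|p-p'|\le p'\le64T^2\varepsilon_n$. In both cases $|p-p'|\le64T^2\sigma(p)$, that is,
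$$
\mathcal G_n\subset\mathcal G(f,64T^2). \tag{2.10}
$$
On the event $\{T_n(f)\le\kappa\}$, Proposition 1(a) now gives the second claim of (c).

If $64T^2\le c_1\varepsilon_n^{-1/2}$, Proposition 1(b) gives $|\hat C_n|\le CT^4r_n(f)$, and $E_fT^4\le C$ by (2.8). The complementary event has probability at most $Cn^{-1/2}$ for $n\ge n_0$, again by (2.8).

On that event we use a deterministic bound. The inclusion (2.10) holds for every member of $\mathcal F$ in place of $f$. If $\mathcal G_n$ contains some $g$, it follows that $\mathcal G_n\subset\mathcal G(g,64\kappa^2)$, so $|\hat C_n|\le Cr_n(g)\le C$ for $n\ge n_0$. If $\mathcal G_n$ is empty, the volume is zero. Altogether
$$
E_f|\hat C_n|\le Cr_n(f)+Cn^{-1/2}\le Cr_n(f).
$$
This proves (b), and the theorem follows. $\square$

### 2.2. The minimax volume

By Theorem 2, questions about the optimal volume reduce to the evaluation of $r_n(f)$. Put $\varrho_n=(\log n/n)^{2/(d+4)}$. Let $\nabla^2\phi$ be the Hessian in the sense of Alexandrov, which exists almost everywhere on $\{f>0\}$, and let $\omega_d$ be the volume of the unit ball.

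**Theorem 3.** *We have $\sup_{f\in\mathcal F}r_n(f)\le C\varrho_n$. For every $f\in\mathcal F$,*
$$
\lim_n\frac{r_n(f)}{\varrho_n}=\Big(\frac d{(d+4)\,2^{d/2}\omega_d}\Big)^{2/(d+4)}\int_{\{f>0\}}f^{(d+2)/(d+4)}\,(\det\nabla^2\phi)^{1/(d+4)} .
$$
*In particular, for $0<\alpha<1/2$ and with the infimum taken over honest bands,*
$$
\inf_{C_n}\sup_{f\in\mathcal F}E_f|C_n|\asymp\Big(\frac{\log n}n\Big)^{2/(d+4)} .
$$

The exponent agrees with that for estimation in total variation found in [19]. The logarithm is needed at every density for which $\det\nabla^2\phi>0$ on a set of positive measure, even by a band designed for that density.

### 2.3. Adaptation to flat pieces and flat directions

Let $\mathcal F(k)$ consist of those $f\in\mathcal F$ whose support is a union of at most $k$ polyhedra with disjoint nonempty interiors, each an intersection of at most $2d$ closed half-spaces, on each of which $\log f$ is affine. The polyhedra may be unbounded.

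**Proposition 2.** *(a) For every $k\ge1$, $\sup_{f\in\mathcal F(k)}r_n(f)\le C\sqrt{k\log(e+k)/n}$.*

*(b) Let $1\le s<d$. Suppose that, in some affine coordinates, $f$ is the product of a log-concave density on $\mathbb R^s$ and the uniform density on a simplex in $\mathbb R^{d-s}$. Then $r_n(f)\le C(\log n/n)^{2/(s+4)}$.*

Thus $\hat C_n$ has expected volume of exact order $n^{-1/2}$ at each fixed $f\in\mathcal F(k)$, although it is honest over all of $\mathcal F$. For comparison, the adaptation results of [12] for the maximum likelihood estimator, which use a stronger loss, concern $d\le3$.

Other rates also occur. For the uniform density on the unit ball, $B(x,t)$ is a lens, and $m(x,t)\asymp(1-\|x\|_2)^{(d+1)/2}$ for every $t$. Integrating $\min\{1,\sqrt{\Lambda(m)/(nm)}\}$ gives
$$
V_n(f)\asymp
\begin{cases}
n^{-1/2},&d=1,2,\\
n^{-1/2}(\log n)^{3/2},&d=3,\\
(\log n/n)^{2/(d+1)},&d\ge4.
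\end{cases}
$$

## 3. Proofs of remaining results

**Proof of Lemma 1.** Fix $x\in\Omega_f$, and write $a=\nabla\phi(x)$, $B_x=B(x,t)$ and $K=\{\psi_x\le t\}$. The set $K$ is closed and convex, with the origin in its interior. Its polar $K^\circ$ is therefore compact, and the support function of $K^\circ$ is $\|\cdot\|_K$. Let $\zeta$ be the centroid of $K^\circ$, a Borel function of $x$. By (F1),
$$
\|h\|_K-\langle\zeta,h\rangle\ge\frac{\|h\|_K+\|-h\|_K}{d+1}.
$$
Convexity and $\psi_x(0)=0$ give $\psi_x(h)\ge t(\|h\|_K-1)$ for all $h$. Define
$$
\ell_x(x+h)=\phi(x)+\langle a,h\rangle+t\,(1+\langle\zeta+a,h\rangle).
$$
Then $u_x(x)=t$. With $z=2+\langle a,h\rangle$, the two preceding inequalities yield
$$
(\ell_x-\phi)(x+h)\le t\Big(z-\frac{\|h\|_K+\|-h\|_K}{d+1}\Big).
$$

Suppose that $u_x(x+h)>0$. Then $z>0$, $u_x(x+h)\le tz$, and
$$
\|h\|_{B_x}=\max(\|h\|_K,\|-h\|_K,|\langle a,h\rangle|)\le(d+1)z+2 .
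$$
Also $f(x+h)\le f(x)e^{2-z}$. With $\gamma=1/(2d+2)$ it follows that, for all $h$,
$$
(fu_x^i)(x+h)\le Ct^if(x)\,e^{-\gamma\|h\|_{B_x}},\qquad i=1,2. \tag{3.1}
$$
Integration proves (a).

For (b), let $w_x\ge0$ be such that $w_x^2(y)$ is the probability density proportional to $e^{-\gamma\|y-x\|_{B_x}}$. By (3.1),
$$
\Gamma(x,x')\le Ct^2p\int w_xw_{x'},\qquad x,x'\in A.
$$
Put $R=\|x'-x\|_{B_x}$. We claim that
$$
\int w_xw_{x'}\le\min(1,CR^{-1/4}). \tag{3.2}
$$
The bound $1$ is the Cauchy–Schwarz inequality, so we may assume $R\ge4$. Choose a linear functional $\theta$ with $|\theta(\cdot)|\le\|\cdot\|_{B_x}$ and $\theta(x'-x)=R$, and let $D=\{y:|\theta(y-x)|\le\sqrt R\}$. Markov's inequality gives $\int_{D^c}w_x^2\le C/\sqrt R$.

If $Y$ has density $w_{x'}^2$, then $\theta(Y-x')$ has an even log-concave density, which is at most $1/R$ outside $(-R/2,R/2)$. The event $\{Y\in D\}$ confines this variable to an interval of length $2\sqrt R$ lying outside $(-R/2,R/2)$. So $\int_Dw_{x'}^2\le2/\sqrt R$. Applying the Cauchy–Schwarz inequality on $D$ and on $D^c$ proves (3.2).

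By symmetry of $\Gamma$, it suffices to integrate over pairs with $f(x')\le f(x)$. For $R_0=p^{-1/(8d)}$ and $x\in A$,
$$
\nu\{x':f(x')\le f(x),\ \|x'-x\|_{B_x}\le R_0\}\le\frac{f(x)R_0^d|B_x|}{P_f(A)}\le p^{1/8}.
$$
Therefore $\iint\Gamma\,d\nu\,d\nu\le Ct^2p\,(p^{1/8}+R_0^{-1/4})\le Ct^2p^{1+\beta}$. $\square$

**Proof of Proposition 1.** Suppose that $t=t_n(x)<1$, and write $m=m(x,t)$. Then $tm=\sqrt{m\Lambda(m)/n}$ and $m\ge\Lambda(m)/n$. If $m\le n^{-1/2}$, this gives $tm\ge\Lambda(m)/n\ge\varepsilon_n/2$. Otherwise $tm\ge n^{-3/4}\ge c\varepsilon_n$. In both cases
$$
\varepsilon_n\le\sigma(m)\le C\,t\,m. \tag{3.3}
$$

(a) We take $c_1<1$, so that (3.3) applies. By (F2), there are affine coordinates with origin $x$ in which $[-1,1]^d$ is contained in $B(x,t)$ and occupies a fixed fraction of its volume. Let $\ell$ be the tangent affine function of $\phi$ at $x$. On the cube, $0\le\phi-\ell\le t$.

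Let $Q$ be a corner cube from (F3), or the cube $[-1/6,1/6]^d$. Then $P_f(Q)\ge cm$. Since $\sigma(p)/p$ is decreasing, (3.3) gives
$$
|P_g(Q)/P_f(Q)-1|\le C\lambda t\le1/2
$$
for small $c_1$.

Consider the convex function $\chi=-\log g-\ell$. The average of $e^{-\chi}$ over $Q$ with weight $e^{-\ell}$ lies in $[e^{-\eta},e^\eta]$, where $\eta=C\lambda t$. So each such $Q$ contains a point where $\chi\le\eta$ and a point where $\chi\ge-\eta$. By (F3), $\chi\le\eta$ on $[-1/3,1/3]^d$. Choose $y\in[-1/6,1/6]^d$ with $\chi(y)\ge-\eta$. Then
$$
\eta\ge\chi(0)\ge2\chi(y)-\chi(2y)\ge-3\eta .
$$
As $\chi(0)=\log(f(x)/g(x))$, this proves (a).

(b) Let $\bar g=\sup\{g:g\in\mathcal G(f,\lambda)\}$. It suffices to find $C_1=C_1(d)\ge1$ such that
$$
\int(\bar g-C_1f)_+\le C\lambda^2r_n(f). \tag{3.4}
$$
Indeed, by (a) the set $\{x\in\Omega_f:\lambda t_n(x)\le c_1\}$ contributes at most $C\lambda r_n(f)$ to the integral in (b). Its complement has $P_f$-measure at most $\lambda r_n(f)/c_1$, and there we use $\sup_g|g-f|\le C_1f+(\bar g-C_1f)_+$.

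Put $q=36\lambda^2\varepsilon_n$, which is at most $36c_1^2$. By (2.9), every $g\in\mathcal G(f,\lambda)$ satisfies
$$
|P_g(Q)-P_f(Q)|\le\tfrac12\max(P_f(Q),q)\quad\text{for every parallelotope }Q. \tag{3.5}
$$
Call $x$ *deep at level $b$* if it is the centre of a parallelotope $Q\subset K_b$ with $b|Q|\ge6^dq$. Let $W_b$ be the set of points of $K_b$ that are not deep at level $b$.

*Step 1: the sets $W_b$ are small.* Let $x\in\Omega_f$ with $t=t_n(x)<1$. Consider a level $b=f(x)e^{-2s}$ with $s\ge t$, and put $s'=\min(s,1)$. The symmetric convex body
$$
\{h\in B(x,t):|\langle\nabla\phi(x),h\rangle|\le s'\}
$$
is contained in $K_b-x$. Its volume is at least $s'|B(x,t)|$, because for $h$ uniform on $B(x,t)$ the variable $\langle\nabla\phi(x),h\rangle$ is symmetric, unimodal and bounded by one. If $x\in W_b$, then (F2) and (3.3) give
$$
e^{-2s}s'm(x,t)\le Cq\le C\lambda^2t\,m(x,t).
$$
In terms of $y=b/f(x)=e^{-2s}$ we have $s'\ge(1-y)/2$, and hence $y(1-y)\le C\lambda^2t$. This last inequality also holds when $0\le s<t$.

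The set $\{b:x\in W_b\}$ thus has measure at most $C\lambda^2t_n(x)f(x)$. The same is trivially true if $t_n(x)=1$. By Fubini's theorem,
$$
\int_0^M|W_b|\,db\le C\lambda^2r_n(f). \tag{3.6}
$$

*Step 2: deep points confine the envelope.* Let $x$ be deep at level $b$, with parallelotope $Q$, and let $g\in\mathcal G(f,\lambda)$. By (3.5), each corner piece of $Q$ contains a point where $g\ge b/2$. By (F3), $g\ge b/2$ on $Q_0=x+(Q-x)/3$.

For any $y\in\mathbb R^d$, the parallelotope $Q'=(y+Q_0)/2$ has volume $6^{-d}|Q|\ge q/b$, and log-concavity gives
$$
P_g(Q')\ge|Q'|\sqrt{g(y)b/2}. \tag{3.7}
$$
Suppose that $g(y)>8b$, so that $P_g(Q')>2b|Q'|$. If $Q'$ were disjoint from $K_b$, then (3.5) would give $P_g(Q')\le\frac32b|Q'|$. So $K_b$ contains a point $(x+y)/2+h/6$ with $h\in Q-x$. It also contains $x-h/6$, and hence the midpoint $x+(y-x)/4$. We have shown that
$$
\{\bar g>8b\}\subset x+4(K_b-x)\qquad\text{for every }x\text{ deep at level }b. \tag{3.8}
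$$

If a deep point exists at level $b$, take it as the origin of polar coordinates. On a given ray, let $\rho$ be the radius of the boundary of $K_b$, and let $\rho_0$ be the supremum of the radii of deep points. By (3.8), points of the ray with $\bar g>8b$ have radius at most $\rho+3(\rho-\rho_0)$. Points with radius in $(\rho_0,\rho]$ lie in $W_b$. Since
$$
(\rho+3(\rho-\rho_0))^d-\rho^d\le3d\,4^{d-1}(\rho^d-\rho_0^d),
$$
integration over directions yields
$$
|\{\bar g>8b\}\setminus K_b|\le C|W_b|. \tag{3.9}
$$

*Step 3: high and low levels.* By (F2), the centroid of $K_b$ is deep whenever $b|K_b|\ge q':=6^dd^{2d}q$. Put $b^*=M/e$. Since $\int_0^M|K_b|\,db=1$, fact (F4) gives $b^*|K_{b^*}|\ge c$. For small $c_1$, the centroid $x^*$ of $K_{b^*}$ is therefore deep, with a parallelotope satisfying $b^*|Q|\ge c$. From (3.7) and $P_g(Q')\le1$ we conclude that $\bar g\le C_1b^*$ everywhere, for some $C_1=C_1(d)\ge8$.

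By (F4), $b|K_b|$ is continuous on $(0,M)$ and tends to zero as $b\to0$. Let $b_*$ be the largest $b\le b^*$ with $b|K_b|=q'$. Then every level in $[b_*,b^*]$ has a deep point, and $b_*\le Cq'b^*\le b^*/32$ for small $c_1$.

By (3.8), $\bar g\le8b_*$ outside a convex body $K'\supset K_{b_*}$ of volume $4^d|K_{b_*}|$. On the other hand, $g(x^*)\ge b^*/2\ge16b_*$ for all $g\in\mathcal G(f,\lambda)$. Log-concavity along rays from $x^*$ implies
$$
\bar g(y)\le16b_*\,2^{-\|y-x^*\|_{K'-x^*}},\qquad y\notin K'.
$$
Thus $\int\min(\bar g,C_1b_*)\le Cb_*|K'|\le Cq$. Together with (3.9) and (3.6), this gives
$$
\begin{aligned}
\int(\bar g-C_1f)_+&=C_1\int_0^{b^*}|\{\bar g>C_1b\}\setminus K_b|\,db\\
&\le\int\min(\bar g,C_1b_*)+C\int_{b_*}^{b^*}|W_b|\,db\le C\lambda^2(\varepsilon_n+r_n(f)).
\end{aligned}
$$
Since $\varepsilon_n\le Cn^{-1/2}\le Cr_n(f)$, inequality (3.4) follows. $\square$

**Proof of Theorem 3.** Put $\phi_0=\log(M/f)$. For integers $j\ge0$, consider the convex body
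$$
E_j=\{(y,s)\in\mathbb R^{d+1}:\phi_0(y)\le s\le j+3\}.
$$
By (F4) and $|K_{M/e}|\le e/M$, its volume is at most $e(j+3)^{d+1}/M$.

Fix $0<t\le1$ and $p>0$, and let
$$
S_j=\{x\in\Omega_f:j\le\phi_0(x)<j+1,\ m(x,t)\le p\}.
$$
Take $x\in S_j$, $0<s\le t/2$ and $z=(x,\phi_0(x)+s)$. If both points $z\pm(h,w)$ lie in $E_j$, then $|w|\le3$ and
$$
0\le\psi_x(\pm h)\le s\pm(w-\langle\nabla\phi(x),h\rangle).
$$
Hence $|w-\langle\nabla\phi(x),h\rangle|\le t/2$ and $h\in4B(x,t)$. It follows that
$$
|(E_j-z)\cap(z-E_j)|\le4^dt|B(x,t)|\le Ctpe^j/M .
$$

The points $z$ of this form fill a set of volume $t|S_j|/2$. Theorem 4 below, in dimension $d+1$, gives
$$
t|S_j|\le CM^{-1}(j+3)^d\,(tpe^j)^{2/(d+2)} .
$$
Multiplying by $Me^{-j}$ and summing over $j$, we find that $t\,P_f(m(\cdot,t)\le p)\le C(tp)^{2/(d+2)}$. By (2.2),
$$
P_f(t_n\ge t)\le C(\varrho_n/t)^{(d+4)/(d+2)} .
$$
The exponent exceeds one. Thus $r_n(f)\le C\varrho_n$, and the functions $t_n/\varrho_n$ are uniformly integrable under $P_f$.

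It remains to find their pointwise limit. By Alexandrov's theorem, $\psi_x(h)=\frac12\langle h,\nabla^2\phi(x)h\rangle+o(\|h\|_2^2)$ for almost every $x\in\Omega_f$. Together with convexity, this gives
$$
\lim_{t\to0}\frac{m(x,t)}{t^{d/2}}=\mu(x):=\frac{2^{d/2}\omega_df(x)}{\sqrt{\det\nabla^2\phi(x)}}\in(0,\infty].
$$
Also $t_n(x)\to0$ by (2.2). If $\mu(x)<\infty$, the equation defining $t_n=t_n(x)$ yields
$$
n\mu(x)\,t_n^{(d+4)/2}\sim\frac d2\log\frac1{t_n}\sim\frac d{d+4}\log n .
$$
So $t_n(x)/\varrho_n\to(d/((d+4)\mu(x)))^{2/(d+4)}$. If $\mu(x)=\infty$, the bound $t_n^2m(x,t_n)\le2\varepsilon_n$ from (2.2) shows that the limit is zero. Integration against $f$ proves the formula.

The limit is positive for the Gaussian density, so the last claim follows from Theorem 2. $\square$

**Proof of Proposition 2.** We begin with a comparison. Suppose that $m(x,t)\ge v\,m'(t)$ for all $t$, where $0<v\le1$ and $m'$ is positive, continuous and nondecreasing. Let $t_n'$ be defined from $m'$ as in (1.3). Then
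$$
t_n(x)\le2v^{-3/4}t_n'. \tag{3.10}
$$
Indeed, if $t=2v^{-3/4}t_n'<1$, then $m(x,t)\ge v\,m'(t_n')$, and (2.1) gives $nt^2m(x,t)/\Lambda(m(x,t))\ge2$.

Next let $\Delta\subset\mathbb R^d$ be a simplex, and let $\pi(x)$ be the product of the barycentric coordinates $y_0,\dots,y_d$ of $x\in\Delta$. If $y_0$ is the largest, one may change each other $y_i$ by up to $y_i/d$ without leaving $\Delta$. This and the Dirichlet integral give
$$
|(\Delta-x)\cap(x-\Delta)|\ge c\,\pi(x)|\Delta|,\qquad\frac1{|\Delta|}\int_\Delta\pi^{-3/4}\le C. \tag{3.11}
$$

(a) Suppose that $\phi$ is affine on $\Delta$ and oscillates there by at most one. Then $m(x,t)\ge c\pi(x)P_f(\Delta)$ for all $t$ and all interior points $x$ of $\Delta$. By (3.10) with constant $m'$, and by (3.11),
$$
\int_\Delta t_nf\le C\sqrt{P_f(\Delta)\Lambda(P_f(\Delta))/n}.
$$

Let $S$ be one of the polyhedra of $f$, and cut it into the layers
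$$
S^{(j)}=S\cap\{j\le\phi-\min\nolimits_S\phi\le j+1\},\qquad j\ge0.
$$
Each layer is a polytope with at most $2d+2$ facets, so it can be triangulated by a bounded number of simplices. Dilation about a minimiser of $\phi$ on $S$ gives $P_f(S^{(j)})\le e^{1-j}(j+1)^dP_f(S)$. Summing over the layers with the help of (2.1), we obtain
$$
\int_St_nf\le C\sqrt{P_f(S)\Lambda(P_f(S))/n}.
$$
If $p_1,p_2,\dots$ are the probabilities of the at most $k$ polyhedra, the inequalities of Cauchy–Schwarz and Jensen give
$$
\sum_i\sqrt{p_i\Lambda(p_i)}\le\Big(k\sum_ip_i\log(e+1/p_i)\Big)^{1/2}\le\sqrt{k\log(e+k)} .
$$

(b) The quantity $r_n(f)$ is affine invariant, so we may write $f(x_1,x_2)=f_1(x_1)1_\Delta(x_2)/|\Delta|$. Then $B(x,t)$ is the product of the corresponding set for $f_1$ with $(\Delta-x_2)\cap(x_2-\Delta)$. By (3.10) and by (3.11) in dimension $d-s$, we have $r_n(f)\le Cr_n(f_1)$. Theorem 3 in dimension $s$ completes the proof. $\square$

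### 3.1. Auxiliary results

The first result is due to Bárány and Larman [1]. It combines their bound for the part of a convex body covered by small caps with their comparison of caps and Macbeath regions.

**Theorem 4.** *For every $D\ge2$ there is a constant $C_D$ such that, for every convex body $E\subset\mathbb R^D$ and every $v>0$,*
$$
\big|\{z\in E:|(E-z)\cap(z-E)|\le v\}\big|\le C_D\,|E|\,(v/|E|)^{2/(D+1)} .
$$

The second is a standard consequence of empirical process theory.

**Proposition 3.** *Inequality (2.8) holds for all $n\ge3$, with constants depending only on $d$.*

*Proof.* Parallelotopes are intersections of $2d$ half-spaces, so they form a Vapnik–Chervonenkis class. The moment bound for such classes in [13], combined with Bousquet's form [2] of Talagrand's inequality, gives the following. For $0<p\le1$ and $z>0$, with probability at least $1-e^{-z}$,
$$
\sup_{Q:P_f(Q)\le p}|P_n(Q)-P_f(Q)|\le C\Big(\sqrt{\frac{p(\Lambda(p)+z)}n}+\frac{\Lambda(p)+z}n\Big).
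$$
Apply this with $p=2^{-i}$ for the integers $0\le i\le\log_2n$, and with $z=\lambda\Lambda(p)$, where $\lambda\ge1$. The exceptional probabilities sum to at most $\sum_i(e+2^i)^{-\lambda}\le Ce^{-\lambda}$.

Every $Q$ satisfies $P_f(Q)\le p\le2\max(P_f(Q),1/n)$ for one of these values of $p$. For that value, the right side above is at most $C\lambda\sigma(P_f(Q))$. Hence $\Pr_f(T_n(f)>C\lambda)\le Ce^{-\lambda}$, which gives (2.8). $\square$
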